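# A Gauss–Bonnet formula and dilogarithm identities for Hitchin representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a weighted sum of the entropies of the Liouville currents of a Hitchin representation, into any split real simple group, is a fixed multiple of the Euler characteristic. This yields sharp volume inequalities. It also shows that on a closed convex projective surface the SRB entropy times the Holmes–Thompson area equals $2\pi|\chi|$, which answers a question of Foulon and Kim. We then extend Bridgeman's orthospectrum identity to Hitchin representations in $\mathrm{PGL}_n(\mathbb R)$, and prove an identity of Luo–Tan type on the Hitchin component of every closed surface.

## 1. Introduction

Let $S$ be a closed oriented hyperbolic surface, $\Gamma=\pi_1S$, and $\partial=\partial\mathbb H^2$. The Liouville current $\mu=du\,dv/(u-v)^2$ on oriented geodesics has length $2\pi^2|\chi(S)|$, whatever the metric [Bo]. Bridgeman and Dumas [BD] cut this volume along a maximal lamination, and each ideal triangle contributes $6\zeta(2)$. Cutting it in other ways later gave the dilogarithm identities of Bridgeman [Br] for bordered surfaces and of Luo and Tan [LT] for closed surfaces.

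For Hitchin representations, the best previous results are as follows.

- The identities of McShane and Basmajian, which decompose a boundary length, were extended by Labourie–McShane [LM], Huang–Sun [HS] and Vlamis–Yarmola [VY]. To my knowledge, neither dilogarithm identity had been extended.
- Bridgeman, Canary, Labourie and Sambarino [BCLS] defined a Liouville volume for $\mathrm{PSL}_n(\mathbb R)$ and observed that it is not constant when $n\ge3$. They proved a sharp lower bound for $n=3$.
- For convex projective surfaces, Foulon and Kim [FK1] showed that the area tends to infinity if the SRB entropy of the Hilbert geodesic flow tends to zero. They left the converse open.

### 1.1 The Gauss–Bonnet formula

Let $G$ be the group of real points of a split adjoint simple group. Let $\mathfrak a$ be a Cartan subspace, with simple roots $\alpha_j$, coroots $\alpha_j^\vee$ and fundamental weights $\omega_j$. Normalize the invariant form so that long roots have square length $2$, and put $d_j=(\alpha_j^\vee,\alpha_j^\vee)/2$. Define $H_0=\sum k_j\alpha_j^\vee$ by $\alpha_j(H_0)=2$ for all $j$, and set
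$$\kappa=\sum_j d_jk_j .$$
For $\mathrm{PGL}_n(\mathbb R)$ we have $d_j=1$, $k_j=j(n-j)$ and $\kappa=\binom{n+1}3$.

A representation $\rho:\Gamma\to G$ is *Fuchsian* if it is a hyperbolic holonomy followed by the principal embedding of $\mathrm{PSL}_2(\mathbb R)$. It is *Hitchin* if it is a deformation of a Fuchsian one. It then has an equivariant limit curve $\xi$ from $\partial$ to the flag manifold $\mathcal F$.

In the $j$-th fundamental representation, the flag $\xi(x)$ determines a highest weight vector $X(x)$ and an extremal covector $Y(x)$, up to scale. The *$j$-th Liouville current* (see [La2, MZ]) is given by
$$\mu_j^\rho([u_1,u_2]\times[v_1,v_2])=\log\left|\frac{\langle Y(u_1),X(v_1)\rangle\langle Y(u_2),X(v_2)\rangle}{\langle Y(u_1),X(v_2)\rangle\langle Y(u_2),X(v_1)\rangle}\right| .$$

For $\varphi\in\mathfrak a^*$, let $\ell^\rho_\varphi$ be the continuous linear function on currents whose value on a closed curve $\gamma$ is $\varphi$ of the Jordan projection of $\rho(\gamma)$. For a current $\nu$, let $h(\nu)$ be the mass of $\nu\times dt$ on $T^1S$ times the entropy of the geodesic flow for the normalized measure. By Abramov's formula, $h(\nu)$ does not depend on the metric.

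**Theorem A.** *Let $\rho,\sigma:\Gamma\to G$ be Hitchin representations.*

1. *(Gauss–Bonnet formula.)*
$$\sum_jd_j\,h(\mu_j^\rho)=\sum_jd_j\,\ell^\rho_{\alpha_j}(\mu_j^\rho)=2\pi^2\kappa\,|\chi(S)| .$$
2. *(Reciprocity.) $\ell^\sigma_{\omega_k}(\mu_j^\rho)=\ell^\rho_{\omega_j}(\mu_k^\sigma)$ for all $j,k$.*
3. *The pairing $\mathbf I(\rho,\sigma)=\sum_jd_j\,\ell^\sigma_{\alpha_j}(\mu^\rho_j)$ is symmetric and at least $2\pi^2\kappa|\chi(S)|$. Equality holds exactly when $\rho(\gamma)$ and $\sigma(\gamma)$ have the same Jordan projection for all $\gamma$.*

For $\mathrm{PGL}_2(\mathbb R)$ these are Bonahon's theorems on intersections of Liouville currents.

Let $i$ be the intersection form, normalized as in [BCLS]. Their Liouville volume is $\mathrm{vol}_L(\rho)=\frac14i(\mu_1,\mu_1)$.

**Corollary B.** *Each of the following inequalities holds for all Hitchin $\rho$, with equality exactly when $\rho$ is Fuchsian.*

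1. *For every $G$, the current $\mu_\rho=\sum d_j\mu_j^\rho$ satisfies $\frac14 i(\mu_\rho,\mu_\rho)\ge\kappa^2\pi^2|\chi(S)|$.*
2. *For $G=\mathrm{PGL}_n(\mathbb R)$ with $3\le n\le6$, we have $\mathrm{vol}_L(\rho)\ge(n-1)^2\pi^2|\chi(S)|$.*

I do not know whether (2) holds for $n\ge7$.

**Corollary C.** *For every convex projective structure on $S$, the SRB entropy of the Hilbert geodesic flow and the Holmes–Thompson area of the Hilbert metric satisfy*
$$h_{\rm SRB}\cdot\mathrm{Area}=2\pi|\chi(S)| .$$

Here the Hilbert metric is normalized to have curvature $-1$ on an ellipse. The Holmes–Thompson and Busemann areas agree up to a universally bounded factor, so this settles the question of Foulon and Kim. The proof also gives $\mathrm{vol}_L=2\pi\,\mathrm{Area}$, a relation anticipated in [FM].

### 1.2 Dilogarithm identities

Now let $G=\mathrm{PGL}_n(\mathbb R)$. Let $L$ be the Rogers dilogarithm, with $L(0)=0$ and $L(1)=\pi^2/6$, and write
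$$[p_1,p_2,p_3,p_4]=\frac{(p_1-p_2)(p_3-p_4)}{(p_1-p_3)(p_2-p_4)} .$$

Let $x_1,\dots,x_4\in\partial$ be in cyclic order, in either direction. Let $\mathbf a=(a_1,\dots,a_4)$ be nonnegative integers with sum $n-2$. The subspaces $\xi^{a_i+1}(x_i)$ project to four distinct lines in the plane $\mathbb R^n/\bigoplus_i\xi^{a_i}(x_i)$. Let $r_{\mathbf a}$ be their cross-ratio, and put
$$\mathcal L(x_1,x_2,x_3,x_4)=\sum_{\mathbf a}L(r_{\mathbf a}).$$
The sum has $\binom{n+1}3$ terms.

**Theorem D.** *Let $\rho$ be Hitchin, and let $\Sigma\subset S$ be a compact connected subsurface with nonempty geodesic boundary. Lift each orthogeodesic of $\Sigma$ to $\mathbb H^2$. Let $x_1x_2$ and $x_3x_4$ be the boundary lines that it joins, labelled in cyclic order. Then*
$$\sum_{\text{unoriented orthogeodesics}}\mathcal L(x_1,x_2,x_3,x_4)=\binom{n+1}3\frac{\pi^2}2|\chi(\Sigma)| .$$

Every Hitchin representation of a bordered surface extends to the double [LM, §9], so the theorem covers all of them. The case $n=2$ is Bridgeman's identity.

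A *theta graph* has two vertices joined by three edges $E_0,E_1,E_2$. Call $(A,B)\in\Gamma^2$ a *theta pair* if, up to simultaneous conjugation, $A=E_1\bar E_0$ and $B=E_2\bar E_0$ for a $\pi_1$-injective embedded theta graph in $S$. There are two kinds.

- The pair is *planar* if the graph thickens to a pair of pants. Its boundary loops are $A$, $B^{-1}$ and $BA^{-1}$.
- The pair is *nonplanar* if the graph thickens to a one-holed torus. Then $A,B$ is a basis of its fundamental group.

Write $\gamma^\pm$ for the attracting and repelling fixed points of $\gamma$. Put $z=(BA^{-1})^+$ and $w=(A^{-1}B)^+$. Let $(x,y)=(B^+,z)$ in the planar case and $(x,y)=(z,B^+)$ in the nonplanar case. Define
$$T_\rho(A,B)=\mathcal L(A^-,x,y,A^+)-\mathcal L(w,x,y,A^+).$$
This is an explicit function of the eigenvectors of $\rho(A)$, $\rho(B)$, $\rho(BA^{-1})$ and $\rho(A^{-1}B)$.

**Theorem E.** *For every Hitchin representation $\rho:\Gamma\to\mathrm{PGL}_n(\mathbb R)$,*
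$$\sum_{[A,B]}T_\rho(A,B)=\binom{n+1}3\pi^2|\chi(S)| .$$
*The sum runs over conjugacy classes of theta pairs and converges absolutely.*

Even for $n=2$ this is a new form of the Luo–Tan identity. Let $l_A,l_B,l_C$ be the lengths of $A$, $B$ and $C=BA^{-1}$, and put
$$s=e^{-(l_A+l_B+l_C)/2},\qquad a=e^{l_A}s .$$
Then the summand is
$$L\Big(\frac{1+s}{1+a}\Big)-L\Big(\frac1{1+a}\Big)\quad\text{(planar)},\qquad L\Big(\frac{1-a}{1-s}\Big)-L(1-a)\quad\text{(nonplanar)}.\tag{1.1}$$

Sections 3 and 4 prove Theorem A and its corollaries by computing a Chern–Simons invariant [CS] in a frame adapted to the limit curve. Sections 5–7 prove Theorems D and E. The two parts share only Section 2.

## 2. The limit curve

Let $e_j,f_j$ be Chevalley generators, with $[e_j,f_j]=\alpha_j^\vee$. Let $F^\pm$ be the standard opposite flags, and let $N^-$ be the unipotent group generated by the $\exp(tf_j)$. Its positive part $N^-_{>0}$ consists of the products $\prod\exp(t_kf_{i_k})$ with all $t_k>0$, taken along a reduced word for the longest element of the Weyl group.

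We use the following facts about Hitchin representations [La1, FG, GW].

**(H1)** The curve $\xi$ is Hölder and depends continuously on $\rho$. It sends distinct points to transverse flags, and $\xi(\gamma^+)$ is the attracting flag of $\rho(\gamma)$.

**(H2)** For each $o\in\partial$ there is $g_o\in G$ such that $\xi(o)=g_oF^-$ and $\xi(x)=g_o\mathbf n(x)F^+$ for $x\neq o$. Here $\mathbf n(x)\in N^-$, and $\mathbf n(x)^{-1}\mathbf n(y)\in N^-_{>0}$ whenever $(o,x,y)$ is counterclockwise.

Let $\eta_j:N^-\to\mathbb R$ be the character with $\eta_j(\exp tf_i)=\delta_{ij}t$. By (H2),
$$m_j^o[x,y]=\eta_j\big(\mathbf n(x)^{-1}\mathbf n(y)\big)$$
defines a nonatomic positive measure of full support on $\partial\setminus\{o\}$. The next lemma is a quantitative form of the known rectifiability of positive curves; compare [PSW].

**Lemma 2.1.** *The curve $\xi$ is rectifiable, and*
$$\mathbf n^{-1}d\mathbf n=\sum_jf_j\,dm^o_j .\tag{2.1}$$
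*Its length measure $m$ satisfies $m(J)\le C|J|^\tau$ on arcs $J$, for some $\tau>0$. It vanishes on porous sets and on sets of Hausdorff dimension zero.*

*Proof.* Write $\mathbf n(x)^{-1}\mathbf n(y)=\prod\exp(t_kf_{i_k})$, and put $\epsilon=\sum t_k=\sum_jm_j^o[x,y]$. The product equals
$$\exp\Big(\sum_jm_j^o[x,y]f_j+O(\epsilon^2)\Big).$$
This gives rectifiability and (2.1), and shows that $m$ is locally comparable to $\sum_jm_j^o$.

Changing $g_o$ multiplies each $m_j^o$ by a constant. So $m_j^o[x,y]/m_j^o[y,y']$ is a continuous, positive, $\Gamma$-invariant function of $(o,x,y,y')$. Harmonic quadruples form a compact set modulo $\Gamma$. Hence, in a coordinate with $o=\infty$, adjacent intervals of equal length have comparable $m_j^o$-measure. Thus $m_j^o$ is doubling, and the remaining assertions are standard properties of doubling measures on the line. ∎

Let $\mathcal T$ be the space of counterclockwise triples $(u,v,p)$ in $\partial$. We identify it with $T^1\mathbb H^2$: a triple gives the vector pointing to $v$ at the foot $\pi(p)$ of the perpendicular from $p$ to the geodesic $uv$. Let $\phi_t$ be the geodesic flow, and orient $\mathcal T$ by $du\wedge dv\wedge dt$.

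Parametrize $\partial$ by the sum of $m$ and Lebesgue measure. When two representations are involved, add both length measures. Then $\xi$ is Lipschitz and $\Gamma$ acts by bi-Lipschitz maps. So $\mathcal T/\Gamma$ is a closed Lipschitz manifold, and its identity map to the smooth manifold $T^1S$ is Lipschitz.

We use Stokes' theorem for Lipschitz maps [Fe, §4.1]. In particular, if $f$ is a Lipschitz map from $\mathcal T/\Gamma$ to a smooth manifold and $\Xi$ is a smooth closed 3-form, then $\int f^*\Xi$ is the pairing of $[\Xi]$ with $f_*[\mathcal T/\Gamma]$.

## 3. Proof of Theorem A

### Step 1. A frame

For $x=(u,v,p)\in\mathcal T$ there is a unique $g(x)\in G$ such that
$$g(x)^{-1}\big(\xi(u),\xi(v),\xi(p)\big)=(F^-,F^+,\mathbf nF^+),\qquad \mathbf n\in N^-,\quad\eta_j(\mathbf n)=1\text{ for all }j .$$
Indeed, the first two flags determine $g$ up to the split torus. The $\eta_j(\mathbf n)$ are nonzero by (H2), and the simple roots identify the torus with a product of copies of $\mathbb R^\times$.

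The element $g$ is a smooth function of the three flags. So $g:\mathcal T\to G$ is equivariant, locally Lipschitz, and continuous in $\rho$. The form $\theta=g^{-1}dg$ descends to $\mathcal T/\Gamma$. Let $\theta_0$ be its $\mathfrak a$-component.

Along the flow, $g(\phi_tx)=g(x)\exp\beta(x,t)$ for an $\mathfrak a$-valued Hölder cocycle $\beta$. By (H1), the periods of $\beta$ are the Jordan projections. Therefore
$$\ell_\varphi(\nu)=\int\varphi(\beta(x,1))\,d(\nu\times dt)=\int\varphi(\theta_0(\partial_t))\,dt\,d\nu .\tag{3.1}$$
The second equality is Fubini's theorem. In the last integral, $\theta_0(\partial_t)\,dt$ denotes the Stieltjes measure $d\beta$ along flow lines.

### Step 2. The Chern–Simons form

Varying $u$ fixes $gF^+$, varying $v$ fixes $gF^-$, and varying $p$ fixes both. By (2.1), $\xi$ is tangent almost everywhere to the sum of the $G$-invariant line fields on $\mathcal F$ given by the simple roots. Hence, almost everywhere,
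$$\theta(\partial_u)\in\sum_ja_je_j+\mathfrak a,\qquad\theta(\partial_v)\in\sum_jb_jf_j+\mathfrak a,\qquad\theta(\partial_p)\in\mathfrak a .\tag{3.2}$$
Locally, $b_j\,dv$ is a continuous nonvanishing multiple of $dm_j^o(v)$. Likewise $a_j\,du$ is such a multiple of $dm_{j^*}^o(u)$, where $j\mapsto j^*$ is the opposition involution.

Let $X_0$ be a highest weight vector of weight $\omega_j$, and $Y_0$ the dual covector. Then $\omega_j(\theta_0)=\langle Y_0g^{-1},d(gX_0)\rangle$. In terms of local choices of $X(v)$ and $Y(u)$, this equals $\partial_v\log|\langle Y(u),X(v)\rangle|\,dv$ plus an exact form. So its differential is $\mu_j$, viewed as a 2-form. The Maurer–Cartan equation now gives
$$\mu_j=d\,\omega_j(\theta_0)=-a_jb_j\,du\wedge dv .\tag{3.3}$$
All exterior derivatives here are taken on $G$ and then pulled back.

Let $\Xi(Z_1,Z_2,Z_3)=(Z_1,[Z_2,Z_3])$ be the Cartan form, a closed bi-invariant 3-form on $G$. For $H\in\mathfrak a$, (3.2) gives
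$$\big(H,[\theta(\partial_u),\theta(\partial_v)]\big)=\sum_ja_jb_j\,(H,\alpha_j^\vee)=\sum_jd_j\,a_jb_j\,\alpha_j(H).$$
Thus $-g^*\Xi=\sum_jd_j\,\mu_j\wedge\alpha_j(\theta_0)$.

For a Fuchsian representation, $X_0$ generates an irreducible $\mathfrak{sl}_2$-module of highest weight $\omega_j(H_0)=k_j$. So $\langle Y(u),X(v)\rangle=(u-v)^{k_j}$ in the coordinate of its hyperbolic structure, and $\mu_j=k_j\mu$.

For general $\rho$, (3.3) shows that $\mu_j$ has one sign and gives every box nonzero mass. It is therefore positive, by continuity in $\rho$. By (3.1),
$$-\int_{\mathcal T/\Gamma}g^*\Xi=\sum_jd_j\,\ell_{\alpha_j}(\mu_j).\tag{3.4}$$
In the Fuchsian case each $\ell_{\alpha_j}$ is hyperbolic length, so (3.4) equals $2\pi^2\kappa|\chi(S)|$.

### Step 3. Invariance under deformation

Let $\rho_s$, $s\in[0,1]$, be a smooth path of Hitchin representations. The frames $g_s$ form a continuous section of a smooth bundle over $T^1S\times[0,1]$, whose slice at $s$ is $(\mathcal T\times G)/\Gamma$ with $\Gamma$ acting on $G$ by $\rho_s$.

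Homotope this section to a smooth one. By Stokes' theorem, this does not change $\int g_s^*\Xi$ for any $s$. The forms $\theta=g_s^{-1}dg_s$ are now a smooth family of flat connections. The relations $d\theta=-\frac12[\theta,\theta]$ and $d\dot\theta=-[\theta,\dot\theta]$ give
$$\int(\dot\theta,[\theta,\theta])=-2\int(\dot\theta,d\theta)=-2\int(d\dot\theta,\theta)=2\int(\dot\theta,[\theta,\theta]).$$
So this integral vanishes, and $\int g_s^*\Xi$ is constant. This proves the second equality in Theorem A(1).

### Step 4. Reciprocity

The 2-form $\omega_j(\theta_0^\rho)\wedge\omega_k(\theta_0^\sigma)$ is the Lipschitz pullback of a smooth form on $(\mathcal T\times G\times G)/\Gamma$. Its differential therefore integrates to zero. By (3.1) and (3.3), this is statement (2).

Since $d_j\alpha_j=\sum_k(\alpha_j^\vee,\alpha_k^\vee)\,\omega_k$, it follows that $\mathbf I$ is symmetric.

### Step 5. Entropy

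**Lemma 3.1.** *Every current $\nu$ satisfies $h(\nu)\le\ell_{\alpha_j}(\nu)$, with equality exactly for the multiples of $\mu_j$.*

For $\mathrm{PSL}_n(\mathbb R)$, the inequality is due to Potrie and Sambarino [PS], and the equality case for $j=1$ is in [BCLS].

*Proof.* For $x=(u,v,p)$, let $J^-(x)$ and $J^+(x)$ be the arcs about $u$ and $v$ of a fixed small visual radius, as seen from $\pi(p)$. Let $m_j^x$ be the measure $m_j^u$ computed with $g_u=g(x)$.

By (3.3) and cocompactness, we have uniformly in $x$
$$\mu_j(J^-(x)\times J)\asymp m_j^x(J)\ \text{ for arcs }J\subset J^+(x),\qquad m_j^x(J^+(x))\asymp1 .$$
Since $\mathrm{Ad}(\exp(-\beta))f_j=e^{\alpha_j(\beta)}f_j$, we also have $m_j^{\phi_tx}=e^{\alpha_j(\beta(x,t))}m_j^x$. Hence, for $t\ge0$,
$$\mu_j\big(J^-(x)\times J^+(\phi_tx)\big)\asymp e^{-\alpha_j(\beta(x,t))}.$$

This says that $\mu_j\times dt$ is a Gibbs measure, with pressure zero, for the Hölder potential $-\alpha_j(\beta(\cdot,1))$. A Gibbs measure is the unique equilibrium state of its potential [BR], which is the assertion. ∎

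Taking $\nu=\mu_j$ completes the proof of (1). Applying the lemma for $\sigma$ to $\nu=\mu_j^\rho$ gives the inequality in (3).

For the equality case, recall that two Hölder potentials of equal pressure have the same equilibrium state exactly when they have the same periods. This proves Theorem A. ∎

## 4. Proofs of the corollaries

**Proof of Corollary B.** Evaluate the defining cross-ratio on the geodesics that cross one period of an axis, and extend by continuity. This gives $i(\nu,\mu_j)=2\ell_{\omega_j+\omega_{j^*}}(\nu)$. Reversing geodesics exchanges $\mu_j$ and $\mu_{j^*}$.

(1) We have $\sum d_j\omega_j=\frac12(H_0,\cdot)=\frac12\sum d_jk_j\alpha_j$. Since $h$ is additive, Lemma 3.1 and Theorem A give
$$\tfrac14i(\mu_\rho,\mu_\rho)=\tfrac12\sum_jd_jk_j\,\ell_{\alpha_j}(\mu_\rho)\ge\tfrac12\kappa\,h(\mu_\rho)=\kappa^2\pi^2|\chi(S)| .$$

(2) Put $\mathsf v=2\pi^2|\chi(S)|$, $h_j=h(\mu_j)$ and $y_j=\ell_{\alpha_j}(\mu_1)-h_1\ge0$. We have
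$$2\sum_{i=2}^{n-2}\omega_i=\sum_j(k_j-2)\alpha_j .$$
Also, $2\omega_1$ is a positive combination of simple roots with coefficient sum $n-1$. Reciprocity, Lemma 3.1 and the Gauss–Bonnet formula give
$$\sum_j(k_j-2)(y_j+h_1)=2\sum_{i=2}^{n-2}\ell_{\omega_1}(\mu_i)\ge(n-1)(\kappa\mathsf v-2h_1).$$
Equivalently, $\sum_j(k_j-2)y_j+\kappa h_1\ge(n-1)\kappa\mathsf v$. For $n\le6$ we have $k_j-2\le n(n+1)/6=\kappa/(n-1)$. So
$$2\,\mathrm{vol}_L=\sum_jy_j+(n-1)h_1\ge(n-1)^2\mathsf v .$$

Fuchsian representations give equality in both parts. Conversely, equality forces a single current to attain equality in Lemma 3.1 for every $j$. This current is $\mu_\rho$ in (1). In (2) it is $\mu_1$ if $n=3$, and $\mu_2$ if $n\ge4$.

Hence all simple roots have the same periods, and the limit cone of $\rho$ is a ray. The Zariski closure of a Hitchin representation is semisimple, and its Lie algebra is either a principal $\mathfrak{sl}_2$ or of real rank at least two [Sa]. The limit cone has nonempty interior in a Cartan subspace of the Zariski closure [Be1]. So $\rho$ is Fuchsian. ∎

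**Proof of Corollary C.** The holonomy is Hitchin, and $\xi$ consists of the boundary points of the convex domain together with their tangent lines. The Hilbert flow is Anosov [Be2]. It is a time change of $\phi_t$ with length function $\ell_H$, where $H=\frac12(\alpha_1+\alpha_2)=\frac12(\omega_1+\omega_2)$.

By (3.3), the conditional measures of $\mu_1$ in the variable $v$ are equivalent to arc length on the boundary of the domain. So $\mu_1$ is the current of the SRB measure; compare [FK2]. Reversal exchanges $\mu_1$ and $\mu_2$, so Theorem A gives $h(\mu_1)=4\pi^2|\chi(S)|$. Thus
$$h_{\rm SRB}=4\pi^2|\chi(S)|/\ell_H(\mu_1).$$

It remains to show that $\ell_H(\mu_1)=2\pi\,\mathrm{Area}$. Let $z_1,z_2,z_3$ be the linear coordinates in the frame $g(x)$. As $p$ varies, the point $g(x)[1:0:1]$ sweeps out the chord from $\xi^1(u)$ to $\xi^1(v)$. The lines $z_1=0$ and $z_3=0$ are the tangent lines at the ends of this chord. So the unit covector dual to the chord's direction is $\frac12d\log(z_1/z_3)$.

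This gives a Lipschitz parametrization of the unit cosphere bundle by $\mathcal T/\Gamma$. The tautological 1-form pulls back to
$$\vartheta=\tfrac12(\theta_{11}-\theta_{33}+\theta_{13}-\theta_{31}).$$
By (3.2) and the Maurer–Cartan equation, $\theta_{13}$, $\theta_{31}$ and their differentials vanish. Hence
$$\int\vartheta\wedge d\vartheta=\tfrac12\ell_H(\mu_1+\mu_2)=\ell_H(\mu_1).$$
By Stokes' theorem, this is twice the symplectic volume of the unit codisc bundle. That volume is $\pi\,\mathrm{Area}$ by definition. ∎

## 5. The dilogarithm measure and Theorem D

From now on $G=\mathrm{PGL}_n(\mathbb R)$ and $M=\binom{n+1}3\pi^2/6$.

We use the Frenet property [La1]. For distinct points $x_i$ and $\sum a_i\le n$, the sum $\bigoplus\xi^{a_i}(x_i)$ is direct. If all the $x_i$ tend to $x$, it tends to $\xi^{\sum a_i}(x)$.

**Lemma 5.1.** *On cyclically ordered quadruples, each $r_{\mathbf a}$ lies in $(0,1)$, and*
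$$\mathcal L(x_1,x_2,x_3,x_4)+\mathcal L(x_2,x_3,x_4,x_1)=M .$$
*Moreover, $\mathcal L$ tends to $0$ as the hyperbolic cross-ratio $[x_1,x_2,x_3,x_4]$ tends to $0$, and tends to $M$ as it tends to $1$.*

*Proof.* By directness, $r_{\mathbf a}$ avoids $0,1,\infty$. As $x_1\to x_2$, the first two lines merge and the others stay distinct, so $r_{\mathbf a}\to0$. Likewise $r_{\mathbf a}\to1$ as $x_2\to x_3$. By connectedness, $r_{\mathbf a}\in(0,1)$.

The displayed relation follows from $L(r)+L(1-r)=\pi^2/6$. The limits are uniform, because $\Gamma$ moves any triple $(x_2,x_3,x_4)$ into a fixed compact set. ∎

Let $\tilde L$ be the alternating function of four distinct points of $\mathbb{RP}^1$ that equals $L([p_1,p_2,p_3,p_4])-\pi^2/12$ on cyclically ordered quadruples. By the five-term relation, its coboundary is locally constant on 5-tuples of distinct points.

Replace $L(r_{\mathbf a})$ by $\tilde L$ in the definition of $\mathcal L$. This gives a smooth, alternating, $G$-invariant function $c$ of four flags in general position. On cyclically ordered quadruples of $\partial$ we have $c=\mathcal L-M/2$. The construction and the next lemma are a real form of Goncharov's [Go].

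**Lemma 5.2.** *The coboundary of $c$ is locally constant on 5-tuples of flags in general position.*

*Proof.* For $\mathbf a\in\mathbb Z_{\geq0}^5$ with sum $n-2$, the flags $F_1,\dots,F_5$ give five points of the projective line of $\mathbb R^n/\bigoplus F_i^{a_i}$. Let $\tilde L_i(\mathbf a)$ be $\tilde L$ of these points with the $i$-th omitted. Then $\sum_i(-1)^i\tilde L_i(\mathbf a)$ is locally constant.

For $\mathbf b$ with sum $n-3$, we get in the same way five points in general position in a projective plane. They lie on a smooth conic. Projection from the $i$-th point identifies this conic with a projective line, and sends the other four points to those that define $\tilde L_i(\mathbf b+\mathbf e_i)$. So $\sum_i(-1)^i\tilde L_i(\mathbf b+\mathbf e_i)$ is also locally constant.

Add the first expressions over all $\mathbf a$, and subtract the second over all $\mathbf b$. The terms that remain are the $\tilde L_i(\mathbf a)$ with $a_i=0$. They form the coboundary of $c$. ∎

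At points $u,v$ where $\xi$ is differentiable, define the density
$$\varepsilon(p,q)=\partial_u\partial_v\,c(u,v,p,q)\,du\,dv ,$$
with $p,q$ held fixed during differentiation. Applying $\partial_u\partial_v$ to Lemma 5.2 gives
$$\varepsilon(p,q)+\varepsilon(q,r)=\varepsilon(p,r).\tag{5.1}$$
Here $p,q,r$ may lie on either side of $uv$. The formula $\varepsilon(p,q)=\varepsilon(p,r)-\varepsilon(q,r)$ extends $\varepsilon$ across $p=q$, as a smooth function of the flags.

By (5.1), $\Omega=\partial_q\varepsilon(p,q)\,dq$ does not depend on $p$. It is a $\Gamma$-invariant signed measure on $\mathcal T$, with locally bounded density with respect to $m\times m\times m$. In particular $|\Omega|(\mathcal T/\Gamma)<\infty$.

For a compact box of counterclockwise arcs, integration gives
$$\begin{aligned}\Omega([u_1,u_2]\times[v_1,v_2]\times[p,q])={}&\mathcal L(u_2,v_2,p,q)-\mathcal L(u_1,v_2,p,q)\\&-\mathcal L(u_2,v_1,p,q)+\mathcal L(u_1,v_1,p,q).\end{aligned}$$

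Now let $x_1,\dots,x_4$ be counterclockwise, and suppose that the open box $(x_1,x_2)\times(x_3,x_4)\times(x_4,x_1)$ has finite $|\Omega|$-mass. Exhaust it by compact boxes. By Lemma 5.1, $\mathcal L(u_2,v_1,p,q)$ tends to $M-\mathcal L(x_1,x_2,x_3,x_4)$, and the other three values tend to $M$. Hence
$$\Omega\big((x_1,x_2)\times(x_3,x_4)\times(x_4,x_1)\big)=\mathcal L(x_1,x_2,x_3,x_4).\tag{5.2}$$
When $x_2=x_3$, the same argument gives the value $M$.

**Proposition 5.3.** $\Omega(\mathcal T/\Gamma)=6M|\chi(S)|=\binom{n+1}3\pi^2|\chi(S)|$.

*Proof.* We decompose along a lamination, as in [BD]. Take a maximal lamination with finitely many leaves and lift it to $\mathbb H^2$. Its endpoints form a countable set, which we discard.

Let $(u,v,p)\in\mathcal T$. A ray to $u$ crosses leaves that shrink to $u$. So the leaves separating $u$ from both $v$ and $p$ form a nonempty closed nested family, and this family has a member farthest from $u$. Choose leaves for $v$ and $p$ in the same way. No leaf separates two of these three, so they are the sides of one complementary triangle. It is the unique triangle whose vertices separate $u,v,p$. We call it the *central triangle*.

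The triples with a given central triangle form three boxes, which are cyclic permutations of one another. These boxes inject into $\mathcal T/\Gamma$, and each has mass $M$ by the remark after (5.2). There are $2|\chi(S)|$ triangles modulo $\Gamma$. ∎

**Proof of Theorem D.** Choose the lamination to contain $\partial\Sigma$, and let $\tilde\Sigma\subset\mathbb H^2$ be a lift of $\Sigma$. Let $W\subset\mathcal T$ be the set of triples whose central triangle lies in $\tilde\Sigma$. By the preceding proof, $W/\pi_1\Sigma$ has finite $|\Omega|$-mass, and
$$\Omega(W/\pi_1\Sigma)=6M|\chi(\Sigma)| .$$

The limit set $\Lambda$ of $\tilde\Sigma$ is porous, so $m(\Lambda)=0$. A triple disjoint from $\Lambda$ lies in $W$ exactly when its points lie in three different components of $\partial\setminus\Lambda$.

So, up to a null set, $W$ is the disjoint union of the boxes (5.2), taken over ordered pairs of distinct components $(x_1,x_2)$ and $(x_3,x_4)$. The group $\pi_1\Sigma$ acts freely on these pairs, and the orbits are the oriented orthogeodesics. Each unoriented orthogeodesic is counted twice, so the sum in Theorem D equals $3M|\chi(\Sigma)|$. ∎

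## 6. Coding geodesics by theta pairs

This section does not involve $\rho$. We attach to each generic geodesic a canonical bi-infinite sequence of simple closed curves, in which consecutive terms form theta pairs.

Call a geodesic in $\mathbb H^2$ *simple* if its projection to $S$ has no transverse self-intersection. A limit of simple geodesics is simple. Let $E\subset\partial$ be the set of endpoints of simple geodesics. It has Hausdorff dimension zero [BS], so $m(E)=0$. A simple ray is asymptotic to a leaf of the lamination on which it accumulates, so it also ends in $E$.

### 6.1 Rectangles

For a theta pair, put $z'=(BA^{-1})^-$ and $w'=(A^{-1}B)^-$. Note that $w=A^{-1}z=B^{-1}z$. Up to reversal, the cyclic order on $\partial$ is
$$\begin{aligned}&A^-,\ w,\ w',\ B^-,\ B^+,\ z,\ z',\ A^+&&\text{(planar)},\\&A^-,\ w,\ z,\ B^+,\ A^+,\ z',\ w',\ B^-&&\text{(nonplanar)}.\end{aligned}\tag{6.1}$$

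The nonplanar order is read from the Cayley tree of $\langle A,B\rangle$, whose edges at a vertex occur in the order $A,B,A^{-1},B^{-1}$.

For the planar order, let $Q$ be the geodesic pair of pants, and let $\tilde Q$ be its lift preserved by $\langle A,B\rangle$. The seams cut $\tilde Q$ into right-angled hexagons. One seam joins the axes of $A$ and $B$. The two hexagons along that seam have their third boundary sides on the lines $ww'$ and $zz'$.

Define two open arcs:

- $U(A,B)$ is the arc between $A^-$ and $w$ that does not contain $B^\pm$;
- $V(A,B)$ is the arc between $B^+$ and $z$ that does not contain $A^\pm$.

Put $R(A,B)=U(A,B)\times V(A,B)$. Then $(B^{-1},A^{-1})$ is also a theta pair, and
$$(u,v)\in R(A,B)\iff(v,u)\in R(B^{-1},A^{-1}).\tag{6.2}$$

The *bridge* of $(A,B)$ is the shortest segment between the half-planes spanned by $U(A,B)$ and $V(A,B)$. Let $D>0$ be its length.

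**Lemma 6.1.** *The number of conjugacy classes of theta pairs with $D\le r$ is bounded by a polynomial in $r$. Formula (1.1) holds.*

*Proof.* Normalize so that $A^-=0$, $A^+=\infty$ and $z=1$. Then $w=e^{-l_A}$. Put $t=B^+$. We have $B(w)=1$, $B'(w)=e^{l_A-l_C}$ and $B'(t)=e^{-l_B}$. The Möbius identity
$$(Bw-Bt)^2=B'(w)B'(t)(w-t)^2$$
gives $|1-t|=a(t-w)$.

So $t=(1+s)/(1+a)$ in the planar case, and $t=(1-s)/(1-a)$ in the nonplanar case. Substituting into $T_\rho$ gives (1.1).

It also shows that $\cosh^{-2}(D/2)=[A^-,w,x,y]$ equals $s/(1+s)$ in the planar case and $s$ in the nonplanar case. In both cases $l_A+l_B+l_C\le2D$. The three simple closed geodesics determine the class of $(A,B)$ up to boundedly many choices, and the number of simple closed geodesics grows polynomially with length [BS]. ∎

### 6.2 Gaps

Let $A\in\Gamma$ represent a simple closed curve, and let $\alpha$ be its axis.

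**Lemma 6.2.** *As $B$ varies, the arcs $V(A,B)$ are pairwise disjoint and cover $\partial\setminus E$. This family of arcs is $A$-invariant. The family, and the type (planar or nonplanar) of each arc, are the same for $A$ and $A^{-1}$.*

*Proof.* Cut $S$ along the curve, and apply the gap theorem of McShane and Mirzakhani [Mc; Mi, §4] to the rays perpendicular to the boundary. In the universal cover it says that the following arcs are disjoint, and contain every endpoint of a perpendicular ray from $\alpha$ that is not simple.

- *Main gaps.* Take a hexagon, with one side on $\alpha$, of a lifted embedded pair of pants. The gap is the arc between the other two boundary lines of this hexagon.
- *Side gaps.* Take a lifted pair of pants in which a seam joins $\alpha$ to another lift $\alpha'$ of the same curve. The gap is the arc beyond $\alpha'$.

By (6.1), the map $B\mapsto V(A,B)$ is a bijection from planar pairs to main gaps. Its inverse takes the boundary line on the $A^-$ side of the gap, and the generator $B$ of its stabilizer that translates towards the gap.

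For a side gap, gluing the two copies of the curve turns the pants into a one-holed torus. The elements that take $\alpha$ to $\alpha'$ form a coset $\{BA^k\}$. Each of them forms a nonplanar pair with $A$, and every nonplanar pair arises exactly once in this way.

In the Cayley tree, $(BA^k)^+$ lies in the branch beginning with $BA^kB$. These points are therefore monotone in $k$, and converge to the two endpoints of $\alpha'$. They divide the side gap into the arcs $V(A,BA^k)$. They also belong to $E$.

These descriptions are invariant under $A$ and do not depend on the orientation of $\alpha$. ∎

Call these arcs the *gaps* of $A$. Write $[v]$ for the gap containing $v\notin E$.

**Lemma 6.3.** *Let $u,v\notin E$. There is a $B$ with $(u,v)\in R(A,B)$ if and only if there is a $B'$ with $(u,v)\in R(B',A)$. In that case both are unique, and*
$$V(A,B)\subsetneq V(B',A),\qquad U(B',A)\subsetneq U(A,B).$$

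*Proof.* Order each side of $\alpha$ from $A^-$ to $A^+$. The arc $U(A,B)$ runs from $A^-$ to $A^{-1}z$. By (6.1), $z$ is the later endpoint of $V(A,B)$ in the planar case, and the earlier endpoint in the nonplanar case.

Hence $B$ exists exactly when $u$ and $v$ are on the same side of $\alpha$ and
$$[Au]<[v],\quad\text{or}\quad[Au]=[v]\text{ is a planar gap}.\tag{6.3}$$
Condition (6.3) is unchanged if we replace $(u,v,A)$ by $(v,u,A^{-1})$, which also reverses the order. By (6.2), this proves the equivalence. The element $B$ is determined by $[v]$, and $B'$ is determined by $[u]$.

Moving $v$ within $[v]\setminus E$ changes neither (6.3) nor $B'$. Since $E$ has empty interior, $V(A,B)\subset V(B',A)$. The inclusion is strict, because $A^+$ is an endpoint of the second arc only. The other inclusion follows from (6.2). ∎

### 6.3 Chains

Fix distinct $u,v\notin E$. By Lemma 6.3, the theta pairs whose rectangles contain $(u,v)$ fall into disjoint bi-infinite *chains* $(A_i,A_{i+1})_{i\in\mathbb Z}$.

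**Theorem 6.4.** *There is exactly one chain. Along it, $A_i^\pm\to v$ as $i\to+\infty$, and $A_i^\pm\to u$ as $i\to-\infty$.*

*Proof.* **Convergence.** Take any chain, and use the subscript $i$ for objects attached to $(A_i,A_{i+1})$. The arcs $V_i$ strictly decrease and the arcs $U_i$ increase.

Suppose that all the $V_i$ contain a common arc $J$. For $i\geq0$, a fixed segment joining the half-planes of $U_0$ and $J$ then joins the half-planes of $U_i$ and $V_i$. So the $D_i$ are bounded above. By Lemma 6.1, the pairs lie in finitely many conjugacy classes, and the $D_i$ are also bounded below. The bridges therefore stay within bounded distance of the fixed segment. Since the pairs are distinct, this contradicts proper discontinuity.

So the $V_i$ shrink to $v$, and $A_{i+1}^+\to v$. The axes of the $A_i$ are simple and $v\notin E$, so $A_i^-\to v$ as well. The limits as $i\to-\infty$ follow from (6.2).

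We also claim that $w_i\to v$.

- For planar pairs, the geodesic from $w_i$ to $A_{i+1}^+$ follows a seam and spirals onto two cuffs. It is therefore simple, and $v\notin E$ forces $w_i\to v$.
- For nonplanar pairs, (6.1) puts $w_i'$ in the arc between $A_{i+1}^+$ and $A_i^-$ that misses $U_0$. This arc shrinks to $v$. Since $w_iw_i'$ is simple, again $w_i\to v$.

Thus both endpoints of $U_i$ tend to $v$, and $\bigcup U_i=\partial\setminus\{v\}$.

**The number of chains is constant.** Let $u'\notin E\cup\{v\}$. Then $u'\in U_i$ for large $i$. So each chain of $(u,v)$ shares a forward tail with exactly one chain of $(u',v)$, and conversely. The number of chains is therefore independent of $u$. By (6.2), it is also independent of $v$.

**The constant is one.** Fix a pants decomposition $\mathcal P$ of $S$. Let $uv$ be a lift of a figure-eight geodesic in one of its pants $P$, lying in the lift $\tilde P$. Then $u,v\notin E$, and $uv$ crosses no lift of a curve of $\mathcal P$. Suppose that $(u,v)\in R(A,B)$.

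If the pair is nonplanar, then the curves $A$ and $B$ cross each other, so some curve of $\mathcal P$ crosses one of them. By (6.2) we may assume that it crosses $A$. The arc $[w,z]$ is a full period of $A$ and lies between $u$ and $v$. Some lift of the curve crosses the axis of $A$ and ends in this arc. That lift crosses $uv$, which is a contradiction.

So the pair is planar. Let $Q$ be its pair of pants. By (6.1), the geodesic $uv$ separates the boundary lines of $\tilde Q$ with endpoints in $[w,B^+]$ from those with endpoints in $[z,A^-]$. Each of the six classes of essential simple arcs in $Q$ has a lift joining these two families:

- The three seams lift to arcs from the axis of $A$ to $ww'$, from the axis of $A$ to the axis of $B$, and from the axis of $B$ to $zz'$.
- The three arcs from a cuff to itself lift to arcs from $ww'$ to $zz'$, from the axis of $A$ to a line in $(w',B^-)$, and from the axis of $B$ to a line in $(z',A^+)$.

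Hence no curve of $\mathcal P$ meets the interior of $Q$. Since $uv$ meets the interior of $\tilde Q$, we get $\tilde Q=\tilde P$.

The geodesic $uv$ crosses a bi-infinite sequence of seams of $\tilde P$. Two consecutive seams meet a common boundary line, which we call their *pivot*. By (6.1), the condition $(u,v)\in R(A,B)$ says exactly that the pivot changes from the axis of $A$ to the axis of $B$, with both elements translating in the direction of travel. The successive changes of pivot form a single chain. ∎

## 7. Proof of Theorem E

### Step 1. Absolute convergence

Choose Riemannian metrics on $\mathcal F$ that depend continuously and equivariantly on a point $o\in\mathbb H^2$. Let $m_o$ be the corresponding length measures of $\xi$. By Lemma 2.1 and cocompactness, an arc of visual angle $\psi$ from $o$ has $m_o$-measure at most $C\psi^\tau$.

The quadruples $(u,v,p,q)$ with $d(\pi(p),\pi(q))\le1$ form a compact set modulo $\Gamma$. Subdividing and using (5.1), we get
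$$|\varepsilon(p,q)|\le C\int dm_o(u)\,dm_o(v)\,do .\tag{7.1}$$
Here $o$ runs, with respect to arc length, over the points of $uv$ within distance $1$ of $[\pi(p),\pi(q)]$. When $(u,v,p)$ and $(u,v,q)$ lie in $\mathcal T$, the same bound holds for the total variation of $\Omega$ along the arc from $p$ to $q$.

**Lemma 7.1.** *For $(p,q)=(B^+,A^+)$, the integral over $R(A,B)$ of the right side of (7.1) is at most $Ce^{-\tau D/2}$.*

*Proof.* By Lemma 6.1, $D$ is bounded below. So every geodesic in $R(A,B)$ passes within a uniform distance of the whole bridge. Let $o_*$ be the midpoint of the bridge.

By thinness of triangles, every point $o$ occurring in (7.1) is within a uniform distance of one of the rays $[o_*,A^+)$ and $[o_*,B^+)$. These rays do not depend on $(u,v)$.

Let $o_k$ be the point at distance $k\in\mathbb Z_{\geq 0}$ from $o_*$ on one of the rays. Suppose that a geodesic $uv$ in $R(A,B)$ passes near $o_k$, say on the side of $o_*$ towards $v$. Then every geodesic from $v$ to $U(A,B)$ passes near $o_k$, and then near the end of the bridge on the side of $U(A,B)$. That end is at distance at least $k+D/2-C$ from $o_k$. Hence
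$$m_{o_k}(U(A,B))\le Ce^{-\tau(k+D/2)} .$$
If $o_k$ is on the side towards $u$, the same bound holds for $V(A,B)$.

The total mass of $m_o$ is bounded. So the points $o$ near $o_k$ contribute at most $Ce^{-\tau(k+D/2)}$ to the integral. Summing over $k$ proves the lemma. ∎

By Lemma 6.1, these bounds are summable over conjugacy classes of theta pairs. All the sums and integrals below therefore converge absolutely.

### Step 2. A single term

We claim that
$$\iint_{R(A,B)}\varepsilon(B^+,A^+)=T_\rho(A,B).\tag{7.2}$$

The integral is the mixed difference of $c(u,v,B^+,A^+)$ over the corners of $R(A,B)$. We may orient both arcs in the direction from $A^-$ to $A^+$, since reversing both does not change the mixed difference.

By Lemma 5.1, the limit of $c$ as $v\to B^+$ does not depend on $u$. So the two corners with $v=B^+$ cancel. What remains is
$$\pm\big(c(w,z,B^+,A^+)-c(A^-,z,B^+,A^+)\big).$$
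The sign is $+$ in the planar case, where $z$ is the later endpoint of $V(A,B)$, and $-$ in the nonplanar case. Since $c$ is alternating, this equals $T_\rho(A,B)$ in both cases.

### Step 3. Summation

Given $(u,v)$ and $p\notin\{u,v\}$, let $\bar p$ be the point with $(u,v,\bar p)\in\mathcal T$ and $\pi(\bar p)=\pi(p)$. Write $\bar A$ for $\overline{A^+}$. By (5.1),
$$\varepsilon(B^+,A^+)=\varepsilon(\bar B,\bar A)+\varepsilon(B^+,\bar B)-\varepsilon(A^+,\bar A).\tag{7.3}$$

Let $Z$ be the set of triples $(u,v,A)$ such that $u,v\notin E$ and $A$ occurs in the chain of $(u,v)$. The group $\Gamma$ acts freely on theta pairs by conjugation. Choose one pair from each orbit. By Lemma 6.3, each of
$$\bigsqcup R(A,B)\times\{A\}\qquad\text{and}\qquad\bigsqcup R(A,B)\times\{B\}$$
is a fundamental domain for $\Gamma$ on $Z$, up to a null set. So the last two terms of (7.3) have the same total integral, and they cancel. With (7.2), this gives
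$$\sum_{[A,B]}T_\rho(A,B)=\sum_{[A,B]}\iint_{R(A,B)}\varepsilon(\bar B,\bar A)=\sum_{[A,B]}\int_{\mathcal T}f_{A,B}\,d\Omega .$$

Here $f_{A,B}(u,v,p)$ is zero unless $(u,v)\in R(A,B)$ and $\pi(p)$ lies between $\pi(A^+)$ and $\pi(B^+)$. In that case it equals $+1$ if $\pi(B^+)$ is the one nearer to $v$, and $-1$ otherwise.

By unfolding, the last sum equals
$$\int_{\mathcal T/\Gamma}\ \sum_{\text{all }(A,B)}f_{A,B}\ d\Omega .$$
For $u,v\notin E$, the inner sum runs over the single chain of Theorem 6.4. The points $\pi(A_i^+)$ tend to $u$ as $i\to-\infty$ and to $v$ as $i\to+\infty$. So the inner sum telescopes to $1$ for all but countably many $p$.

Since $m(E)=0$ and $m$ has no atoms, the inner sum equals $1$ almost everywhere for $|\Omega|$. By Proposition 5.3,
$$\sum_{[A,B]}T_\rho(A,B)=\Omega(\mathcal T/\Gamma)=\binom{n+1}3\pi^2|\chi(S)| .\qquad∎$$

## References

- [BCLS] M. Bridgeman, R. Canary, F. Labourie, A. Sambarino, *Simple root flows for Hitchin representations*, Geom. Dedicata 192 (2018).
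- [BD] M. Bridgeman, D. Dumas, *Distribution of intersection lengths of a random geodesic with a geodesic lamination*, Ergodic Theory Dynam. Systems 27 (2007).
- [Be1] Y. Benoist, *Propriétés asymptotiques des groupes linéaires*, Geom. Funct. Anal. 7 (1997).
- [Be2] Y. Benoist, *Convexes divisibles I*, in Algebraic Groups and Arithmetic, Tata Institute, 2004.
- [Bo] F. Bonahon, *The geometry of Teichmüller space via geodesic currents*, Invent. Math. 92 (1988).
- [BR] R. Bowen, D. Ruelle, *The ergodic theory of Axiom A flows*, Invent. Math. 29 (1975).
- [Br] M. Bridgeman, *Orthospectra of geodesic laminations and dilogarithm identities on moduli space*, Geom. Topol. 15 (2011).
- [BS] J. Birman, C. Series, *Geodesics with bounded intersection number on surfaces are sparsely distributed*, Topology 24 (1985).
- [CS] S.-S. Chern, J. Simons, *Characteristic forms and geometric invariants*, Ann. of Math. 99 (1974).
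- [Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.
- [FG] V. Fock, A. Goncharov, *Moduli spaces of local systems and higher Teichmüller theory*, Publ. Math. IHÉS 103 (2006).
- [FK1] P. Foulon, I. Kim, *Sinai–Ruelle–Bowen measure entropy of geodesic flow on convex projective surfaces*, arXiv:2206.11553.
- [FK2] P. Foulon, I. Kim, *Thermodynamic formalism on SRB measures of compact convex projective manifolds, geometry and counting*, arXiv:2609.39454.
- [FM] X. Flamm, G. Martone, *Holmes–Thompson area of inscribed polygons and convex projective structures*, arXiv:2601.04009.
- [Go] A. Goncharov, *Explicit construction of characteristic classes*, Adv. Soviet Math. 16 (1993).
- [GW] O. Guichard, A. Wienhard, *Anosov representations: domains of discontinuity and applications*, Invent. Math. 190 (2012).
- [HS] Y. Huang, Z. Sun, *McShane identities for higher Teichmüller theory and the Goncharov–Shen potential*, arXiv:1901.02032.
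- [La1] F. Labourie, *Anosov flows, surface groups and curves in projective space*, Invent. Math. 165 (2006).
- [La2] F. Labourie, *Cross ratios, surface groups, PSL(n,R) and diffeomorphisms of the circle*, Publ. Math. IHÉS 106 (2007).
- [LM] F. Labourie, G. McShane, *Cross ratios and identities for higher Teichmüller–Thurston theory*, Duke Math. J. 149 (2009).
- [LT] F. Luo, S. P. Tan, *A dilogarithm identity on moduli spaces of curves*, J. Differential Geom. 97 (2014).
- [Mc] G. McShane, *Simple geodesics and a series constant over Teichmüller space*, Invent. Math. 132 (1998).
- [Mi] M. Mirzakhani, *Simple geodesics and Weil–Petersson volumes of moduli spaces of bordered Riemann surfaces*, Invent. Math. 167 (2007).
- [MZ] G. Martone, T. Zhang, *Positively ratioed representations*, Comment. Math. Helv. 94 (2019).
- [PS] R. Potrie, A. Sambarino, *Eigenvalues and entropy of a Hitchin representation*, Invent. Math. 209 (2017).
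- [PSW] M. B. Pozzetti, A. Sambarino, A. Wienhard, *Anosov representations with Lipschitz limit set*, Geom. Topol. 27 (2023).
- [Sa] A. Sambarino, *Infinitesimal Zariski closures of positive representations*, J. Differential Geom. 128 (2024).
- [VY] N. Vlamis, A. Yarmola, *Basmajian's identity in higher Teichmüller–Thurston theory*, J. Topol. 10 (2017).
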